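\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Int}{int}

\title{Smooth Euclidean 4--spaces with continuous symmetry are standard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smoothing of Euclidean 4--space with an effective smooth circle action is diffeomorphic to $\R^4$, and deduce that every metric on every exotic $\R^4$ has discrete isometry group. In particular, every smoothing with a barrier 3--sphere has few symmetries, which Taylor proved under an additional hypothesis.

Discreteness cannot be strengthened to injectivity into the diffeotopy group: we show that every orientation-preserving diffeomorphism of the universal $\R^4$ of Freedman and Taylor is isotopic to the identity. This answers a question of Gompf.
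\end{abstract}

\maketitle

An \emph{exotic} $\R^4$ is a smooth manifold homeomorphic but not diffeomorphic to $\R^4$. A \emph{metric} is a Riemannian metric of class at least $C^1$, complete or not. We use two terms of Taylor \cite{T2}. A manifold has \emph{few symmetries} if each of its metrics has finite isometry group. A topologically flat $S^3$ in a smoothing $E$ of $\R^4$ is a \emph{barrier} if it meets its image under every smooth embedding of a neighborhood of it into $E$. Taylor proved that $E$ has few symmetries if it has a barrier whose inside embeds smoothly in no integral homology 4--sphere. The barrier makes the isometry group compact, and the condition on the inside makes it discrete. Discreteness turns out to need no hypothesis at all.

\begin{thmA}
Let $E$ be any exotic $\R^4$. No Lie group of positive dimension acts smoothly, properly and effectively on $E$, and the isometry group of every metric on $E$ is discrete. Every smoothing of $\R^4$ with a barrier has few symmetries.
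\end{thmA}

\noindent\textbf{Remarks}\quad
The closest earlier result is \cite[Theorem 2.1]{T2}: if the circle acts on $E$, then each compact submanifold of $E$ embeds in a homology 4--sphere. Gompf \cite[Theorem 3.5]{G} restated Taylor's theorem for the somewhat larger class of \emph{full} smoothings, whose definition keeps the condition on homology spheres. These results say nothing about small exotic $\R^4$'s, such as the uncountably many open subsets of the standard $\R^4$ found in \cite{DF}.

One cannot replace ``discrete'' by ``finite'' \cite[Theorem 1.6]{G}. Theorem \ref{finite} determines exactly when the compact submanifolds of $E$ force finiteness. We do not settle the problem, dating from 1984, of whether some exotic $\R^4$ admits no nontrivial finite group action \cite{Ed}.

\begin{proof}[Proof of Theorem A]
Suppose a Lie group of positive dimension acts smoothly, properly and effectively on a smoothing $E$ of $\R^4$. The closure of a nontrivial one parameter subgroup is either a torus or a copy of $\R$. In the first case $E$ is standard by Theorem \ref{standard} below. In the second, $\R$ acts properly, hence freely, so $E$ is diffeomorphic to $V\times\R$ for a contractible 3--manifold $V$. Such a product is diffeomorphic to $\R^4$, by McMillan's theorem \cite{Mc} and the Poincar\'e conjecture \cite{MT}; see \cite{CN} for the smooth statement.

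The isometry group of a metric is a Lie group, and its action is proper and of class $C^1$ \cite{MS,CH,MZ}, \cite[Theorem I.4.7]{KN}. A proper $C^1$ action is smooth for some $C^1$--equivalent smooth structure \cite{Il}, and that structure is diffeomorphic to the given one. So on an exotic $\R^4$ the group has dimension $0$. The last assertion is a case of Theorem \ref{finite}(a).
\end{proof}

The natural strengthening of Theorem A would be that no nontrivial isometry of an exotic $\R^4$ is even isotopic to the identity. Gompf asked whether this holds \cite[Question 1.7]{G}, having proved it for many isometric actions. It is false. Let $U$ be the universal $\R^4$ of Freedman and Taylor \cite{FT}, an exotic $\R^4$ in which every smoothing of $\R^4$ embeds.

\begin{thmB}
Every orientation-preserving diffeomorphism of $U$ is smoothly isotopic to the identity. On the other hand, $\Z$ and every finite subgroup of $SO(4)$ act effectively on $U$ by orientation-preserving isometries of complete metrics.
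\end{thmB}

As in \cite{G}, isotopies need not have compact support. Theorem B is proved in Section \ref{sec:univ}, which is independent of the other sections.

\section{Invariant 3--spheres near a puncture.}

Let $M$ be a topological 4--manifold without boundary, let $\infty\in M$, and let $W$ be a connected smoothing of $M-\infty$. The main example is $M=S^4$. A smooth circle action on $W$ extends to a continuous action on $M$ fixing $\infty$. Indeed, if $B$ is a closed coordinate ball about $\infty$, then $S^1\cdot\partial B$ is compact in $W$. An orbit which passes close enough to $\infty$ therefore misses $\partial B$, and so stays in $B$. This section is devoted to the following result.

\begin{theorem}\label{spheres}
Suppose $S^1$ acts smoothly and effectively on $W$. Then every neighborhood of $\infty$ contains an invariant closed topological 4--ball $D$ such that $\infty\in\Int D$ and $\partial D$ is a smooth 3--sphere in $W$.
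\end{theorem}

Like Taylor, we work in the orbit space. The new ingredient is the simple connectivity of the end. When there are no exceptional orbits we use it as in the classical study of 3--manifolds simply connected at infinity \cite{Wa}. In the presence of exceptional orbits we combine it with the orbifold theorem, which Chen \cite{Ch} has applied to circle actions on closed 4--manifolds.

\begin{proof}
Let $F\subset M$ be the fixed set. By a theorem of Conner and Floyd (\cite{CF}, \cite[Chapter V]{Bo}), the fixed set of a continuous circle action on a manifold is locally connected, and its components are integral cohomology manifolds of even codimension. Codimension $0$ does not occur here, since the action on $W$ is smooth and effective. Cohomology 2--manifolds are surfaces \cite[V.16.32]{Br}. So near $\infty$ the set $F$ is either the point $\infty$ or a surface.

It follows that $\infty$ has arbitrarily small connected, invariant, open neighborhoods which meet $F$ in $\{\infty\}$ or in an open 2--disk. Replace $M$ by one of them, so that $F$ itself is a point or an open disk. Fix an open coordinate ball $B$ about $\infty$, as small as we please, and another such neighborhood $N\subset B$. Put $N^\circ=N-\infty$. This is a connected, orientable smooth manifold. Since a punctured 4--ball is simply connected,
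\begin{equation}\label{null}
\text{every loop sufficiently near $\infty$ is null-homotopic in $N^\circ$.}\tag{$*$}
\end{equation}

An invariant smooth 3--sphere $Y\subset N^\circ$ is bicollared in $B$, so it bounds a topological ball $D\subset B$ by the Schoenflies theorem \cite{Bn}. This ball is invariant, because $S^1$ is connected and $\Int D$ is a component of $M-Y$. We must find $Y$ with $\infty\in D$.

\begin{lemma}\label{lens}
Let $Y\subset N-F$ be an invariant smooth closed 3--manifold which is a union of two solid tori and has finite first homology. Then $Y$ is a 3--sphere and $\infty\in D$.
\end{lemma}

\begin{proof}
The torsion in the first homology of a closed 3--manifold bicollared in $\R^4$ has the form $A\oplus A$ \cite{Ha}. As $H_1(Y)$ is finite cyclic, it vanishes, and so $Y\cong S^3$.

If $D$ missed $F$, it would be a smooth compact manifold with a nowhere zero vector field tangent to its boundary. This is impossible, since $\chi(D)=1$. Thus $D\cap F$ is nonempty. It is open and closed in the connected set $F$, because $Y\cap F=\emptyset$. Hence $F\subset D$.
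\end{proof}

Call an orbit \emph{exceptional} if its isotropy group is finite and nontrivial. There are three cases.

\smallskip
\emph{Case 1: there are exceptional orbits arbitrarily near $\infty$.}
By \eqref{null}, some exceptional orbit $c$ is null-homotopic in $N^\circ$. Let $\Z/m$, $m>1$, be its isotropy group. The set $F\cap N^\circ$ is empty or a smooth surface, whose meridians are principal orbits. Making the null-homotopy transverse to $F$, we see that in $\pi_1(N-F)$ the class of $c$ lies in the normal closure of a principal orbit. The same is then true in some compact, connected, invariant, codimension $0$ submanifold $P\subset N-F$.

The quotient $O=P/S^1$ is a compact, connected, orientable 3--orbifold with cyclic local groups. The homomorphism $\pi_1(P)\to\pi_1^{\rm orb}(O)$ kills principal orbits and takes $c$ to the image of a generator of its local group $\Z/m$. That local group therefore maps trivially to $\pi_1^{\rm orb}(O)$, so $O$ is not covered by a manifold.

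By \cite[Corollary 1.3]{BLP}, a compact, connected, orientable 3--orbifold with no bad 2--suborbifold is the quotient of a manifold by a finite group. Hence $O$ contains a bad 2--suborbifold. This is a 2--sphere with two cone points of orders $m_1\ne m_2$, where order $1$ is allowed. Its preimage $Y$ is a union of two solid tori, with Seifert invariants $(m_1,b_1)$ and $(m_2,b_2)$. The fractions $b_i/m_i$ are in lowest terms and have different denominators, so $m_1b_2+m_2b_1\neq0$. The absolute value of this integer is the order of $H_1(Y)$, and Lemma \ref{lens} applies.

\smallskip
In the other two cases we take $N$ so small that the action on $N-F$ is free.

\smallskip
\emph{Case 2: $F=\{\infty\}$.}
Now $N^\circ\to O=N^\circ/S^1$ is a principal bundle over an orientable 3--manifold. By \eqref{null} the boundary map $\pi_2(O)\to\pi_1(S^1)$ is onto. This map is evaluation of the Euler class, so its kernel is a proper $\pi_1(O)$--invariant subgroup. The sphere theorem \cite[Theorem 4.3]{He} gives an embedded sphere whose class is outside this subgroup. Its preimage $Y$ is a circle bundle over $S^2$ with nonzero Euler number, and Lemma \ref{lens} applies.

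\smallskip
\emph{Case 3: $F$ is a disk.}
Now $O=N^\circ/S^1$ is a smooth 3--manifold whose boundary is the open annulus $F\cap N^\circ$. By \eqref{null}, a small essential loop in this annulus is null-homotopic in $O$. The loop theorem \cite[Theorem 4.2]{He} gives a neatly embedded disk $d\subset O$ with $\partial d$ essential in the annulus. Its preimage $Y$ is a smooth submanifold transverse to $F$. It is the union of $D^2\times S^1$ and a solid torus having the orbits as meridians, so $Y\cong S^3$. The set $D\cap F$ is a compact region in the plane $F$ with frontier $\partial d$. It is therefore the disk bounded by $\partial d$, and this disk contains $\infty$.
\end{proof}

\section{From invariant spheres to standard smoothings.}

We keep the notation of Section 1.

\begin{theorem}\label{standard}
Suppose $S^1$ acts smoothly and effectively on $W$. Then the end of $W$ at $\infty$ has a closed neighborhood diffeomorphic to $S^3\times[0,\infty)$. If $W$ is homeomorphic to $\R^4$, then $W$ is diffeomorphic to $\R^4$.
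\end{theorem}

The first assertion needs the action only near the end. Thus an exotic $\R^4$ whose end is not standard has no circle action even outside a compact set.

The next lemma is due to Fintushel \cite{Fi} and Pao \cite{Pa}, given the 3--dimensional Poincar\'e conjecture. They work with locally smooth actions, while we need a diffeomorphism, so we reproduce Pao's replacement trick in the smooth category.

\begin{lemma}\label{pao}
A smooth homotopy 4--sphere $\Sigma$ with a nontrivial smooth circle action is diffeomorphic to $S^4$.
\end{lemma}

\begin{proof}
We may assume the action is effective. By Smith theory, the fixed set of $S^1$, and of each subgroup of prime order, is a 2--sphere or a pair of points. The orbit space is simply connected.

Suppose first that the action is semifree. If it fixes a 2--sphere, the orbit space is $D^3$ by the Poincar\'e conjecture, and $\Sigma\cong\partial(D^3\times D^2)$. If it fixes two points, the complement of linear balls about them is a principal bundle over $S^2\times I$, again by the Poincar\'e conjecture. This complement is then $S^3\times I$, and $\Sigma\cong S^4$ by Cerf's theorem \cite{Ce}.

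Otherwise there are exactly two fixed points, and the weights at one of them are coprime integers $m>n\ge1$. A subgroup of prime order dividing $m$ fixes a 2--sphere $S$, which the circle rotates with speed $m$ and with the two fixed points as poles. The normal bundle of $S$ is an equivariant complex line bundle of degree $0$. Hence it has the same weight at both poles and is equivariantly a product. So $S$ has a neighborhood $S^2\times D^2$ on which the action is
\[
\theta_{m,n}(t)(x,z)=(R_t^m x,\;t^nz),
\]
where $R_t$ is rotation through $t\in S^1$.

Choose $k$ so that $m'=m-2kn$ satisfies $|m'|\le n$. The loop $z\mapsto R_z^{2k}$ is null-homotopic in $SO(3)$. Hence there is a diffeomorphism $\tau$ of $S^2\times D^2$ which equals $(x,z)\mapsto(R_{z/|z|}^{2k}x,z)$ near the boundary. Near the boundary we then have $\tau\theta_{m',n}\tau^{-1}=\theta_{m,n}$. Replacing the action on $S^2\times D^2$ by $\tau\theta_{m',n}\tau^{-1}$ gives a new effective smooth action on the same manifold $\Sigma$. Its weights are $|m'|$ and $n$, so the largest weight has decreased. After finitely many steps the action is semifree.
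\end{proof}

\begin{proof}[Proof of Theorem \ref{standard}]
By Theorem \ref{spheres} there is a neighborhood basis $D_1,D_2,\dots$ at $\infty$ of invariant balls, bounded by smooth 3--spheres, with $D_{i+1}\subset\Int D_i$. Every smooth circle action on $S^3$ is smoothly conjugate to a linear one \cite{Ra}. So we can cap off the smooth compact manifold $A_i=D_i-\Int D_{i+1}$ equivariantly with two linear 4--balls. The result is homeomorphic to $S^4$, and so is diffeomorphic to $S^4$ by Lemma \ref{pao}. By the uniqueness of smoothly embedded balls, $A_i\cong S^3\times I$. Stacking these products gives $D_1-\infty\cong S^3\times[0,\infty)$.

If $W$ is homeomorphic to $\R^4$, take $M=S^4$. Then $M-\Int D_1$ is also an invariant topological ball, and it is a smooth submanifold of $W$. Capping it off and applying Lemma \ref{pao} shows that it is a standard smooth ball. So $W$ is a standard ball with an open collar attached.
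\end{proof}

\section{Compact sets and few symmetries.}

In this section smoothings are oriented, and embeddings and diffeomorphisms preserve orientation. Two smoothings of $\R^4$ are \emph{compactly equivalent} if every compact, codimension $0$ submanifold of either embeds in the other \cite[Section 3]{G}.

\begin{theorem}\label{finite}
Let $E$ be a smoothing of $\R^4$.
\begin{itemize}
\item[(a)] If some compact subset of $E$ meets its image under every diffeomorphism of $E$, then $E$ has few symmetries.
\item[(b)] All smoothings compactly equivalent to $E$ have few symmetries if and only if $E$ has a compact, codimension $0$ submanifold $K$ such that $K\sqcup K$ does not embed in $E$.
\end{itemize}
\end{theorem}

The passage from such a compact set to compactness of the isometry group is Taylor's \cite[Theorem 1.1]{T2}, as extended by Gompf. The use of infinite end sums to produce isometries is also from \cite{G}.

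\begin{proof}
(a) The standard $\R^4$ has no such subset, so $E$ is exotic and its isometry groups are discrete. Since the action is proper, only finitely many isometries can take a given compact set to a set meeting it. So the orientation-preserving isometries, which have index at most $2$, form a finite group.

(b) Suppose $K$ exists and $E'$ is compactly equivalent to $E$. Then $K$ embeds in $E'$ but $K\sqcup K$ does not, so (a) applies to $E'$.

Suppose instead that no such $K$ exists. By iteration, any finite number of disjoint copies of any compact submanifold embed in $E$. Exhaust $E$ by compact connected submanifolds $K_j$ with connected boundary. Disjoint copies of $K_j$ in $E$ have connected complement, so they can be tubed together. Thus every finite boundary sum of copies of $K_j$ embeds in $E$.

Let $E'$ be obtained from the standard $\R^4$ by end summing a copy of $E$ along each ray $\{(n,0,0,t):t\ge0\}$, $n\in\Z$, equivariantly under translation. Each compact subset of $E'$ lies in one of the boundary sums above, and $E$ embeds in $E'$. So $E'$ is compactly equivalent to $E$. But $\Z$ acts freely and properly on $E'$, and hence preserves a metric.
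\end{proof}

\section{Isotopies of the universal $\R^4$.}\label{sec:univ}

We now prove Theorem B. The plan is to write a diffeomorphism as a product of diffeomorphisms, each of which fixes a neighborhood of one of two parallel families of 2--disks. Such a factorization is easy to find among homeomorphisms, and we then smooth it one factor at a time.

Greek letters $\alpha,\beta,\gamma$ denote smoothings, usually of the fixed topological space $\R^4$. For a homeomorphism $h$, the smoothing $h^*\alpha$ is the one which makes $h$ a diffeomorphism from $h^*\alpha$ to $\alpha$. Cohomology is \v Cech cohomology with $\Z/2$ coefficients. We use three published results.

\smallskip
(i) \emph{Difference classes} (\cite[Essay IV]{KS}, \cite[Section 8.3]{FQ}). Two smoothings of a manifold $M$ which agree near a closed set $X\supset\partial M$ have a difference class $\Delta_X(\alpha,\beta)\in H^3(M,X)$. It is additive. It is natural under homeomorphisms, restriction to open sets, products with $\R$, and passage to a smaller $X$. If $\dim M=4$, it vanishes exactly when $\alpha$ and $\beta$ are \emph{concordant rel} $X$. This means that some smoothing of $M\times I$ restricts to $\alpha$ and $\beta$ at the two ends and is a product near the ends and near $X\times I$.

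\smallskip
(ii) \emph{Quinn's theorem} (\cite[Sections 8.2 and 8.7]{FQ}). Let $M$ be a connected, noncompact 4--manifold. A smoothing near $\partial M$ extends to a smoothing $\alpha$ of $M$. Every element of $H^3(M,\partial M)$ is $\Delta_{\partial M}(\alpha,\beta)$ for some other extension $\beta$.

\smallskip
(iii) \emph{The theorem of Freedman and Taylor} \cite{FT}. There is a smoothing $H$ of the closed half-space $\R^4_+$ with the following property. Write $(M,\alpha)\natural H$ for the result of replacing a closed tubular neighborhood of a proper ray, which is a standard half-space, by $H$. Let $M$ be a connected, oriented, one-ended 4--manifold, possibly with boundary. If $\alpha$ and $\beta$ are concordant rel $\partial M$, then $(M,\alpha)\natural H$ and $(M,\beta)\natural H$ are diffeomorphic by a map which is the identity near $\partial M$.

\smallskip
Statement (iii) is their trivialization of topologically trivial, smooth, proper $h$--cobordisms, applied to the concordance. We need it only when the end is that of $\R^4$, where the choice of ray is immaterial \cite{CG}. By definition $U=\Int H\cong\R^4\natural H$.

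For a compact set $X\subset\R^4$, write $\alpha\equiv_X\beta$ if the two smoothings agree near $X$ and $\Delta_X(\alpha,\beta)=0$. This is an equivalence relation. A change of smoothing supported in the interior of a closed half-space $V$ disjoint from $X$ preserves the equivalence class, because $H^3(V,\partial V)=0$.

Call a smoothing of $\R^4$ \emph{universal} if every neighborhood of infinity contains a copy of $H$ as a closed subset. Pullbacks of universal smoothings by orientation-preserving homeomorphisms are universal. Every $\equiv_X$ class contains a universal smoothing. To get one, take a standard half-space missing $X$, choose inside it an infinite, locally finite family of disjoint standard half-spaces, and replace each of these by $H$. By (i) and (iii), every universal smoothing is diffeomorphic to $U$. We fix a universal smoothing $\gamma$ and identify $U$ with $(\R^4,\gamma)$.

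If a compact set $X$ has connected complement, then in any smoothing near $X$ it has arbitrarily small compact smooth neighborhoods $Q$ with connected complement. Indeed, start with any compact smooth neighborhood, and drill out arcs missing $X$ which join its complementary components.

\begin{lemma}\label{homog}
Let $X$ be compact with connected complement, and let $\alpha\equiv_X\beta$ be universal smoothings. Then $\alpha=h^*\beta$ for a homeomorphism $h$ which is the identity near $X$.
\end{lemma}

\begin{proof}
In each of $\alpha$ and $\beta$, replace a copy of $H$ far from $X$ by a standard half-space. This gives smoothings $\alpha_0\equiv_X\beta_0$. They are concordant rel a small enough neighborhood $Q$ as above. Apply (iii) to $\R^4-\Int Q$, and extend by the identity over $Q$.
\end{proof}

Let $A_X$ be the set of homeomorphisms $h$ of $\R^4$ which are the identity near $X$ and satisfy $h^*\alpha\equiv_X\alpha$ for every smoothing $\alpha$. This is a group. We have $aA_Xa^{-1}=A_{a(X)}$ for every homeomorphism $a$, and $A_X\subset A_Y$ if $Y\subset X$. If $X$ is a ball, then $H^3(\R^4,X)=0$, so $A_X$ contains every homeomorphism which is the identity near $X$.

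\begin{lemma}\label{indep}
If $h$ is the identity near $X$ and $h^*\alpha\equiv_X\alpha$ for one smoothing $\alpha$, then $h\in A_X$.
\end{lemma}

\begin{proof}
Let $\beta$ be another smoothing. Since $H^3(\R^4)=0$, there is a concordance from $\alpha$ to $\beta$. Extend it by products to a smoothing $\Theta$ of $\R^4\times\R$. The difference class of $(h\times1)^*\Theta$ and $\Theta$ lies in
\[
H^3(\R^4\times\R,X\times\R)\cong H^3(\R^4,X).
\]
It restricts to $\Delta_X(h^*\alpha,\alpha)$ at one end and to $\Delta_X(h^*\beta,\beta)$ at the other. These two classes are therefore equal.
\end{proof}

Let $B\subset\R^4$ be a closed round ball about the origin. Call $(X,Y)$ a \emph{$B$--pair} if $X\cap Y=B$ and each of $X$ and $Y$ is the union of $B$ with finitely many topological 2--disks. Then $X$, $Y$ and $X\cup Y$ have trivial $H^3$, so their complements are connected by Alexander duality. Since $H^*(\R^4,B)=0$, the Mayer--Vietoris sequence gives an isomorphism
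\begin{equation}\label{MV}
H^3(\R^4,X\cup Y)\longrightarrow H^3(\R^4,X)\oplus H^3(\R^4,Y).\tag{$**$}
\end{equation}

\begin{lemma}\label{patch}
Let $(X,Y)$ be a $B$--pair.
\begin{itemize}
\item[(a)] If $\alpha\equiv_X\beta$ and $\alpha\equiv_Y\beta$, then $\alpha\equiv_{X\cup Y}\beta$.
\item[(b)] If $\alpha$ and $\beta$ agree near $B$, there is a universal smoothing $\gamma'$ with $\gamma'\equiv_X\alpha$ and $\gamma'\equiv_Y\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the injectivity of \eqref{MV}.

For (b), let $V$ be an open neighborhood of $B$ on which $\alpha=\beta$. The compact sets $X-V$ and $Y-V$ are disjoint, so $\alpha$ near $X$ and $\beta$ near $Y$ combine to give a smoothing near $X\cup Y$. Apply (ii) outside a small neighborhood $Q$ of $X\cup Y$ to extend it to a smoothing $\gamma_0$ of $\R^4$. By \eqref{MV}, the classes $\Delta_X(\gamma_0,\alpha)$ and $\Delta_Y(\gamma_0,\beta)$ are the restrictions of a single class. This class comes from $H^3(\R^4,Q)$ if $Q$ is small enough. By (ii) it equals $\Delta_Q(\gamma_0,\gamma')$ for some $\gamma'$, which we may take to be universal.
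\end{proof}

The next lemma is the main step.

\begin{lemma}\label{factor}
Let $(X_0,X_1)$ be a $B$--pair, and let $g$ be a diffeomorphism of $U$ which is the identity near $B$. Then $g$ is a product of diffeomorphisms of $U$, each of which is the identity near $X_0$ or near $X_1$.
\end{lemma}

\begin{proof}
Write $A_i=A_{X_i}$. We first show that $g$ lies in the group generated by $A_0$ and $A_1$. For this we use the \emph{standard} smoothing of the underlying $\R^4$.

There is a larger round ball $B^+$ near which $g$ is the identity. Choose a radial flow, standardly smooth and compactly supported in $\R^4-B$, whose time one map $r$ has $r(B^+)\supset X_0$. Then $rgr^{-1}\in A_{r(B^+)}\subset A_0$. The open sets $\R^4-X_0$ and $\R^4-X_1$ cover $\R^4-B$. By the fragmentation lemma \cite[Lemma 2.1.8]{Ba}, $r$ is a product of standard diffeomorphisms, each compactly supported in one of these two sets. Each factor lies in $A_0$ or $A_1$ by Lemma \ref{indep}.

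Thus $g=a_1a_2\cdots a_k$, with factors alternately in $A_0$ and $A_1$. We prove the lemma for all diffeomorphisms of $U$ of this form, by induction on $k$. The case $k\le1$ is trivial. By symmetry assume $a_1\in A_0$. Put $\alpha=a_1^*\gamma$. This is a universal smoothing with $\alpha\equiv_{X_0}\gamma$.

Suppose $k=2$. Since $g^*\gamma=\gamma$, we also have $\alpha=(a_2^{-1})^*\gamma\equiv_{X_1}\gamma$. By Lemmas \ref{patch}(a) and \ref{homog}, $\alpha=b^*\gamma$ for some $b$ which is the identity near $X_0\cup X_1$. Then $g=(a_1b^{-1})(ba_2)$ is the required factorization.

Suppose $k\ge3$. Put $Z=X_0\cup a_2(X_0)$. Since $a_2$ fixes $X_1$ pointwise, $(Z,X_1)$ is a $B$--pair. By Lemma \ref{patch}(b) there is a universal $\gamma'$ with
\[
\gamma'\equiv_Z\alpha,\qquad \gamma'\equiv_{X_1}\gamma .
\]
Then $\gamma'\equiv_{X_0}\alpha\equiv_{X_0}\gamma$, so $\gamma'\equiv_{X_0\cup X_1}\gamma$ by Lemma \ref{patch}(a). Lemma \ref{homog} gives homeomorphisms $b$ and $c$ with
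\[
b^*\gamma=\gamma'=c^*\alpha,
\]
where $b$ is the identity near $X_0\cup X_1$ and $c$ is the identity near $Z$. By Lemma \ref{indep}, $b\in A_1$ and $c\in A_Z$. In particular $a_2^{-1}ca_2\in A_0$.

The map $f=a_1cb^{-1}$ satisfies $f^*\gamma=\gamma$, so it is a diffeomorphism of $U$. It is the identity near $X_0$. Finally,
\[
f^{-1}g=(ba_2)\,(a_2^{-1}c^{-1}a_2a_3)\,a_4\cdots a_k
\]
is a diffeomorphism of $U$ written as an alternating product of length $k-1$.
\end{proof}

Let $B_t\subset\R^4$ be the closed round ball of radius $t$. Let $\mathcal D_n$ be the group of diffeomorphisms of $U$ which are smoothly isotopic to the identity through diffeomorphisms fixing $B_n$ pointwise. The next lemma is a relative form of an engulfing argument of Taylor \cite[Section 2]{T1}.

\begin{lemma}\label{engulf}
For each $n\ge1$ there is a $B_n$--pair $(X_0,X_1)$ with the following property. If $V$ is an open neighborhood of $X_0$ or of $X_1$, then $\varphi(V)\supset B_{n+1}$ for some $\varphi\in\mathcal D_{n-1}$.
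\end{lemma}

\begin{proof}
Choose compact, connected, smooth submanifolds $C_0$ and $K$ of $U$, with connected boundaries, such that
\[
B_{n-1}\subset\Int C_0,\qquad C_0\subset\Int B_{n-1/2},\qquad B_{n+2}\subset\Int K .
\]
Then $K$ is obtained from $C_0$ by attaching handles of index $1$, $2$ and $3$, in that order. Let $C$ be the union of $C_0$ and the 1--handles, and let $N$ be the union of $C$ and the 2--handles. We use twice that a homotopy of arcs in a 4--manifold can be replaced by a smooth ambient isotopy, by general position.

The cocores of the 3--handles are arcs which miss $B_{n-1}$ and end outside $B_{n+2}$. The pair $(\Int B_{n+2}-B_{n-1},\ \Int B_{n+2}-B_{n+1})$ is 1--connected. So these arcs can be moved off $B_{n+1}$ by an isotopy supported in $\Int B_{n+2}-B_{n-1}$. The set $U-\Int N$ can be shrunk into any neighborhood of the union of $U-\Int K$ and the cocores. Hence some element of $\mathcal D_{n-1}$ takes $N$ to a set containing $B_{n+1}$.

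Similarly, the pair $(U-B_{n-1/2},\ \Int B_n-B_{n-1/2})$ is 1--connected. So the cores of the 1--handles can be moved into $\Int B_n$ by an isotopy supported off $B_{n-1/2}$. After shrinking the 1--handles we obtain $\psi\in\mathcal D_{n-1}$ with $\psi(C)\subset\Int B_n$. Replace $C$ and $N$ by their images under $\psi$. The conclusion of the previous paragraph still holds for the new $N$.

In each 2--handle of $N$ choose two disjoint parallel cores, labeled $0$ and $1$. Let $X_i$ be the union of $B_n$ and the cores labeled $i$. Then $(X_0,X_1)$ is a $B_n$--pair. An open neighborhood $V$ of $X_i$ contains $C$ and a core of each 2--handle. So an element of $\mathcal D_{n-1}$ shrinks $N$ into $V$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Rescale the coordinates so that $B_1$ lies in the interior of a smooth ball in $U$. By the disk theorem, any orientation-preserving diffeomorphism of $U$ is isotopic to one, $g_1$, which is the identity near $B_1$.

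Suppose $g_n$ is the identity near $B_n$. Take the $B_n$--pair of Lemma \ref{engulf}, and factor $g_n=f_1\cdots f_k$ by Lemma \ref{factor}. For each $j$ there is $\varphi_j\in\mathcal D_{n-1}$ such that $\varphi_jf_j\varphi_j^{-1}$ is the identity near $B_{n+1}$. Put
\[
g_{n+1}=(\varphi_1f_1\varphi_1^{-1})\cdots(\varphi_kf_k\varphi_k^{-1}).
\]
This is the identity near $B_{n+1}$. Deforming each $\varphi_j$ to the identity gives an isotopy from $g_n$ to $g_{n+1}$ through diffeomorphisms which fix $B_{n-1}$ pointwise.

Run the $n$th isotopy during the interval $[1-2^{1-n},1-2^{-n}]$, making it stationary near the endpoints, and let the map at time $1$ be the identity. On each compact set, this family is the identity for all times close enough to $1$. So it is a smooth isotopy from $g_1$ to the identity.

For the second assertion, let $G$ be a finite subgroup of $SO(4)$ or an infinite cyclic group of translations. In the standard $\R^4$ choose an infinite, locally finite family of disjoint tubular neighborhoods of rays, freely permuted by $G$. Replace them equivariantly by copies of $H$. The result is a universal smoothing, so it is diffeomorphic to $U$. The group $G$ acts on it properly and effectively, and therefore preserves a complete metric.
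\end{proof}

\end{document}
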